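\documentclass[runningheads]{llncs}

\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PHP}{\mathrm{PHP}}

\begin{document}

\title{The size of bounded-depth Frege refutations of Tseitin-formulas on all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Bounded-depth Frege refutations of Tseitin-formulas}
\institute{}
\maketitle

\begin{abstract}
A Tseitin-formula places a parity constraint on each vertex of a graph $G$, and the structure of $G$ governs how hard the formula is to refute. We determine this dependence for Frege systems of every constant depth, up to one logarithmic factor in the exponent. If $G$ is connected and has treewidth $k$, then every depth-$d$ refutation has size $2^{\Omega(k^{1/d}/\log k)}$, while for bounded degree size $2^{O(dk^{1/d})}|V(G)|$ suffices. On expanders this gives 3-CNF-formulas in $n$ variables that require size $2^{\Omega(n^{1/d}/\log n)}$. Earlier bounds were obtained through grids, which cannot give an exponent above $n^{1/(2d)}$. Our proof reduces the lower bound to the construction of shallow decision trees over an expander. It builds these trees with a switching lemma for random embeddings of an expander into an arbitrary graph. The same lemma gives a lower bound of $2^{N^{1/d}/\mathrm{polylog}(N)}$ for the pigeonhole principle with $N$ holes.
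\end{abstract}

\section{Introduction}

Frege systems are the textbook calculi of propositional logic. Bounding the depth of their formulas gives a hierarchy of proof systems that starts with resolution. Superpolynomial lower bounds for every constant depth $d$ go back to Ajtai~\cite{Ajtai}, and exponential ones to~\cite{PBI,KPW}. The latter have the form $2^{n^{\varepsilon}}$ with $\varepsilon$ exponentially small in $d$. For circuits, the right dependence on the depth has long been known: parity requires size $2^{\Omega(n^{1/d})}$ in depth $d+1$~\cite{Hastad86}. A long line of work aims at bounds of the same strength for proofs, with Tseitin-formulas in the role of the parity function~\cite{UF,BenSasson,PRST,HastadGrid,HR}.

A Tseitin-formula $T(G,c)$ says that a set of edges of a graph $G$ has degrees of prescribed parities~\cite{Tseitin}. For regular resolution, it is understood which graphs make these formulas hard. Improving on~\cite{IRSS}, de Colnet and Mengel~\cite{dCM} proved that, for bounded degree, the shortest refutation has length $2^{\Theta(\tw(G))}$ up to polynomial factors. The upper bound is from~\cite{AR}, and the lower bound was extended to unbounded degree in~\cite{IRS}. We prove the corresponding statement for every level of the Frege hierarchy, with the loss of one logarithm.

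\begin{theorem}\label{thm:main}
Let $T(G,c)$ be an unsatisfiable Tseitin-formula whose graph is connected and has treewidth $k\ge2$. For all $d\ge1$, every depth-$d$ Frege refutation of $T(G,c)$ has size $2^{\Omega(k^{1/d}/\log k)}$. The hidden constant is absolute.
\end{theorem}

The exponent $1/d$ is optimal for every class of graphs of bounded degree.

\begin{theorem}\label{thm:upper}
If moreover $G$ has maximum degree at most a constant $\Delta$, then $T(G,c)$ has a depth-$d$ Frege refutation of size $2^{O(dk^{1/d})}|V(G)|$.
\end{theorem}

\begin{corollary}
Fix $d$ and a class of unsatisfiable Tseitin-formulas on connected graphs of bounded degree, and write $n=|V(G)|$. The class has depth-$d$ refutations of polynomial size if $\tw(G)=O((\log n)^d)$, and only if $\tw(G)=O((\log n\log\log n)^d)$.
\end{corollary}

The closest earlier results concern grids. For the $n\times n$ grid, H{\aa}stad~\cite{HastadGrid} proved a bound of $2^{n^{\Omega(1/d)}}$. H{\aa}stad and Risse~\cite{HR} raised the exponent to $\tilde\Omega(n^{1/(2d-1)})$ and, in the final version of their paper, to $\tilde\Omega(n^{1/d})$. Galesi, Itsykson, Riazanov and Sofronova~\cite{GIRS} used the grid minor theorem to obtain $2^{\tw(G)^{\Omega(1/d)}}$ for all graphs. They also gave an upper bound with exponent $\tw(G)^{O(1/d)}$, which Theorem~\ref{thm:upper} makes precise. A passage through grids cannot close the gap between these bounds, because a cubic expander on $n$ vertices has treewidth $\Omega(n)$ but no grid minor of side larger than $\sqrt n$. Pitassi, Rossman, Servedio and Tan~\cite{PRST} worked on expanders directly and obtained $n^{\Omega((\log n)/d^2)}$. For cubic expanders, Theorem~\ref{thm:main} gives $2^{\Omega(n^{1/d}/\log n)}$. To our knowledge, this is the first lower bound for 3-CNF-formulas that reaches the exponent of the circuit bound for parity at every constant depth.

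Our method also applies to the pigeonhole principle $\PHP_N$ with $N$ holes, even with the functionality and onto axioms. Here H{\aa}stad~\cite{HastadPHP} proved $2^{N^{\Omega(1/d)}}$ by restricting the principle to a grid. By Theorem~\ref{thm:upper}, that route is again limited to the exponent $N^{1/(2d)}$.

\begin{theorem}\label{thm:php}
Every depth-$d$ Frege refutation of $\PHP_N$ has size at least $2^{N^{1/d}/(\log N)^{O(d)}}$.
\end{theorem}

The proof has two steps. The first is the method of evaluations~\cite{PBI,KPW,UF}. A refutation cannot exist if all its formulas can be represented by shallow decision trees over the edges of an expander. As in~\cite{PRST,HastadGrid}, we build these trees one depth at a time, each time replacing the graph by a smaller one whose edges correspond to paths.

The second step, which is our main contribution, is the switching lemma for this replacement. We map the vertices of an expander $H$ independently into $G$ and join them by random paths. The lemma says that a DNF of width $t$ becomes a shallow decision tree as soon as the expected number of paths through each vertex is below $\varepsilon/t$, for a constant $\varepsilon$. Nothing else is assumed about $G$, and the paths may intersect. The proof is an encoding argument in the style of Razborov~\cite{Razborov}, phrased with a searcher as in~\cite{Kelley,Lyu}. The difficulty is that paths share endpoints, so a searcher who learns one path can predict its neighbors. We overcome it with two ideas. The decision tree queries a buffer around each term, and the searcher never needs to know the paths in the buffer to account for their values. Also, the searcher is told in advance which few edges of $H$ will be charged, and it is shown all paths away from them. It can then test local consistency by itself.

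\section{Preliminaries}

\paragraph*{Notions on Graphs.}
For $W\subseteq V(G)$, we write $E(W)$ for the edges with at least one endpoint in $W$. For $Q\subseteq E(G)$, we write $V(Q)$ for the endpoints of the edges in $Q$. Two edges are \emph{distant} if every path between an endpoint of one and an endpoint of the other has length at least~$3$. Logarithms are binary.

We fix a large even constant $D$ and a constant $B\ge1200$ such that, for every $n\ge B$, there is a simple $D$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $D/100$~\cite{Friedman}. From now on, \emph{expander} means such a graph. The expander mixing lemma gives:
\begin{equation}\label{eq:sparse}
\text{every set of at most $n/100$ vertices induces average degree at most $D/50$.}
\end{equation}
Each edge is distant from all but at most $4D^3$ edges. Hence any $u$ edges contain at least $u/(4D^3)$ pairwise distant ones.

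Throughout, $m$ is a positive integer and $s:=8D(D+1)m$. All expanders that we use have at least $Bs$ vertices.

\paragraph*{Tseitin-Formulas and Flow Systems.}
Let $\A$ be $\Z_2$ or $\Z$. The second case is needed only for Theorem~\ref{thm:php}. Orient the edges of a connected graph $G$ arbitrarily. For $x\in\A^{E(G)}$, let $\partial x(v)$ be the sum of $x$ over the edges leaving $v$ minus the sum over the edges entering $v$. We identify a path $P$ from $u$ to $v$ with the unit flow along it, so $\partial P=1_u-1_v$.

A \emph{flow system} on $G$ consists of a charge function $c:V(G)\to\A$ with $\sum_vc(v)=1$ and a set $\Omega$ of values. We take $\Omega=\Z_2$ if $\A=\Z_2$, and $\Omega=\{-M,\dots,M\}$ for some $M\ge1$ if $\A=\Z$. The constraint $\chi_v$ of a vertex $v$ is $\partial x(v)=c(v)$. On an expander, we always put charge $1$ on one vertex and $0$ on all others.

For $\A=\Z_2$, the \emph{Tseitin-formula} $T(G,c)$ has one clause for every $v$ and every assignment to $E(\{v\})$ that violates $\chi_v$. All unsatisfiable Tseitin-formulas on connected graphs arise in this way.

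An \emph{assignment} is a map $\pi$ from a set of edges to $\Omega$. We write $V(\pi)$ for the endpoints of these edges. One assignment \emph{contains} another if it extends it. An assignment is \emph{valid on} $W$ if its domain is $E(W)$ and it satisfies $\chi_v$ for all $v\in W$.

\paragraph*{Bounded-Depth Frege.}
Formulas are built from literals, which have depth $0$, with $\bigvee$ and $\bigwedge$ of unbounded arity. Negation is defined by De Morgan's laws. A \emph{line} is a finite set $\Gamma$ of formulas and stands for $\bigvee\Gamma$. A refutation of a CNF-formula $F$ derives the empty line from the clauses of $F$ and the axioms $\{A,\neg A\}$ with the rules
\[
\frac{\Gamma}{\Gamma,\Gamma'}\qquad
\frac{\Gamma,A\quad\ \Gamma,\neg A}{\Gamma}\qquad
\frac{\Gamma,A_1,\dots,A_u}{\Gamma,\bigvee_jA_j}\qquad
\frac{\Gamma,A_1\ \ \cdots\ \ \Gamma,A_u}{\Gamma,\bigwedge_jA_j}.
\]
Lines may be reused. The \emph{size} of a refutation is its number of symbols. It has \emph{depth $d$} if $\bigvee\Gamma$ has depth at most $d$ for every line $\Gamma$. Thus depth $1$ is resolution. Other common presentations of Frege systems shift the depth by an additive constant.

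\paragraph*{Decision Trees.}
A decision tree over a flow system queries edges, has one child for each value in $\Omega$, and has leaves labeled $0$ or $1$. We identify a branch with the assignment given by its answers, and we call it a $0$-branch or a $1$-branch according to its leaf. The \emph{height} of the tree is the maximal number of queries on a branch.

\section{Reduction From Refutations to Evaluations}

This section states what has to be constructed in order to rule out a refutation. We fix a flow system on an expander $H$ with $n\ge Bs$ vertices.

\subsection{Consistent Assignments in Expanders}

A set $W\subseteq V(H)$ is \emph{closed} if every vertex outside $W$ has at most $D/10$ neighbors in $W$. Intersections of closed sets are closed, so every $W$ has a smallest closed superset $\cl(W)$. An assignment is \emph{consistent} if it is contained in an assignment that is valid on some closed set. Restrictions of consistent assignments are consistent. Closures of this kind are a standard tool for Tseitin-formulas, see e.g.~\cite{PRST}.

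\begin{lemma}\label{lem:closure}
If $|W|\le n/200$, then $|\cl(W)|\le2|W|$.
\end{lemma}
\begin{proof}
Assume $W\ne\emptyset$. We obtain $\cl(W)$ by repeatedly adding a vertex with more than $D/10$ neighbors in the current set. If $|W|$ vertices were added, we would have a set of $2|W|$ vertices inducing average degree above $D/10$. This contradicts~\eqref{eq:sparse}.\qed
\end{proof}

\begin{lemma}\label{lem:consistent}
\begin{enumerate}
\item[(a)] A consistent assignment whose domain contains $E(\{v\})$ satisfies $\chi_v$.
\item[(b)] If $Q$ contains the domain of a consistent assignment $\pi$ and $|Q|\le n/400$, then $\pi$ has a consistent extension with domain $Q$.
\item[(c)] If $W$ is a union of three closed sets and $|W|\le n/200$, then every assignment that is valid on $W$ is consistent.
\end{enumerate}
\end{lemma}
\begin{proof}
If $W$ is closed and $E(\{v\})\subseteq E(W)$, then $v\in W$. This gives (a).

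For (b) and (c), we first prove a claim. Let $W\subseteq W'$ with $|W'|\le n/100$, and suppose that every vertex outside $W$ has at most $3D/10$ neighbors in $W$. Then every assignment that is valid on $W$ extends to one that is valid on $W'$.

By~\eqref{eq:sparse}, we can order $W'\setminus W$ so that each vertex has at most $D/50$ neighbors before it. We assign the remaining edges of these vertices in this order. When we reach $v$, at most $D/3$ of its edges have values. Over $\Z_2$, one free edge suffices to satisfy $\chi_v$. Over $\Z$, the free edges must contribute an integer of absolute value at most $MD/3+1\le2MD/3$, which they can. This proves the claim.

Part (c) follows with $W'=\cl(W)$. For (b), let $\pi$ be contained in an assignment $\pi'$ that is valid on a closed set $W''$. For each edge in the domain of $\pi$, choose an endpoint in $W''$, and let $W\subseteq W''$ be the closure of the chosen vertices. Apply the claim to the restriction of $\pi'$ to $E(W)$ and to $W'=\cl(V(Q))$.\qed
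\end{proof}

\subsection{Evaluations}

Let $\Pi$ be a depth-$d$ refutation of $F$ of size $S$. Let $\mathcal A$ consist of the formulas $\bigvee\Gamma$ for the lines $\Gamma$ of $\Pi$, their subformulas, and the negations of all these. Then $|\mathcal A|\le4S$.

\begin{definition}
Let $i\ge1$. An \emph{evaluation of level $i$} on $H$ assigns to every $A\in\mathcal A$ of depth at most $i$ a decision tree $\T_A$ of height at most $s$ such that:
\begin{enumerate}
\item[(E1)] $\T_{\neg A}$ is $\T_A$ with all leaf labels flipped.
\item[(E2)] If $A=\bigvee_jA_j$, then every consistent $1$-branch of $\T_A$ contains a $1$-branch of some $\T_{A_j}$. Moreover, no consistent assignment contains both a $0$-branch of $\T_A$ and a $1$-branch of some $\T_{A_j}$.
\item[(E3)] If a line $C$ is a clause of $F$, then $\T_{\bigvee C}$ has no consistent $0$-branch.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:noeval}
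There is no evaluation of level $d$.
\end{lemma}
\begin{proof}
Suppose there is one. An assignment makes $A$ \emph{true} or \emph{false} if it contains a $1$-branch or a $0$-branch of $\T_A$, respectively. By Lemma~\ref{lem:consistent}(b), a consistent assignment to at most $2s$ edges can be consistently extended by at most $s$ edges so that it decides any given formula.

Say that $\tau$ \emph{blocks} a set of formulas if no consistent extension of $\tau$ makes one of them true. Call a line $\Gamma$ \emph{wrong} if $\T_{\bigvee\Gamma}$ has a consistent $0$-branch. By (E2), such a branch blocks $\Gamma$. Conversely, if a consistent assignment to at most $2s$ edges blocks $\Gamma$, then $\Gamma$ is wrong, as we see by extending it to decide $\bigvee\Gamma$. In particular, the empty line is wrong.

Consider the first wrong line, and a consistent $\pi$ on at most $s$ edges that blocks it. By (E3), the line is not a clause of $F$. It is not an axiom $\{A,\neg A\}$, since we can extend $\pi$ to decide $A$. If it is obtained by weakening, then $\pi$ blocks the premise. In the other three cases, extend $\pi$ to $\tau$ deciding the cut formula or the introduced formula. For a cut, $\tau$ blocks one of the two premises. An introduced formula is false under $\tau$. If it is $\bigvee_jA_j$, then $\tau$ blocks the premise by (E2). If it is $\bigwedge_jA_j$, then $\tau$ makes some $A_j$ false by (E1) and (E2), and so it blocks the $j$-th premise. In all cases an earlier line is wrong, a contradiction.\qed
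\end{proof}

\section{Random Embeddings}\label{sec:embed}

We now introduce the substitutions with which evaluations will be built.

\begin{definition}
A \emph{routing} in $G$ consists of a distribution $\nu$ on $V(G)$ and, for all $u,v$ in its support, a distribution on paths from $u$ to $v$. Its \emph{random path} is obtained by drawing $u$ and $v$ independently from $\nu$ and then a path between them. The routing has \emph{load} $p$ if each vertex lies on the random path with probability at most $p$.
\end{definition}

\begin{lemma}\label{lem:routing}
Every graph of treewidth $k\ge2$ has a routing of load $O((\log k)/k)$. Every expander on $n$ vertices has a routing of load $6(\log n)/n$ whose paths have length at most $2\log n$.
\end{lemma}
\begin{proof}
We use the following known consequence of the approximate max-flow min-cut theorem for vertex capacities~\cite{LR,FHL}, see~\cite[Section~3]{Marx}. A graph of treewidth $k$ has a set of $\Theta(k)$ vertices and a flow that sends $\Omega(1/(k\log k))$ units between every two of them, with at most one unit passing through each vertex. Take $\nu$ uniform on this set and choose paths in proportion to their flow.

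In an expander, let $\nu$ be uniform and $L=\lceil\log n\rceil$. A random walk of length $L$ from $u$ ends in $v$ with probability at least $1/n-100^{-L}\ge1/(2n)$. Condition the walk on ending in $v$ and erase its loops. Each walk is at most twice as likely as it is for the stationary random walk, so the load is at most $2(L+1)/n$.\qed
\end{proof}

Fix flow systems $(c,\Omega_G)$ on $G$ and $(c_H,\Omega_H)$ on an expander $H$ over the same group, and a routing of load $p$ in $G$. For every $b:V(G)\to\A$ with sum $0$, fix a distribution $\gamma_b$ on $\{a\in\A^{E(G)}:\partial a=b\}$. We require these distributions to be \emph{stable}, which means that
\[
\gamma_b(a)\le2\,\gamma_{b+\alpha\partial P}(a+\alpha P)
\]
for all $b$, all $a$, all $\alpha\in\Omega_H$ and all paths $P$ of the routing. Over $\Z_2$, the uniform distributions are stable.

A \emph{random embedding} of $H$ into $G$ is drawn as follows.
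\begin{enumerate}
\item Draw a \emph{label} $\beta(u)$ from $\nu$, independently for each $u\in V(H)$. For $f:V(H)\to\A$, write $\beta_*f(v):=\sum_{u\in\beta^{-1}(v)}f(u)$.
\item For each edge $h=(u,v)$ of $H$, independently draw a path $P_h$ from $\beta(u)$ to $\beta(v)$ according to the routing.
\item Draw $a$ from $\gamma_b$, where $b=c-\beta_*c_H$.
\end{enumerate}
The embedding maps values $z$ for the edges of $H$ to the values
\begin{equation}\label{eq:subst}
x=a+\sum_hz_hP_h,\qquad\text{which satisfy}\qquad\partial x-c=\beta_*(\partial z-c_H).
\end{equation}
It is \emph{in range} if $x\in\Omega_G^{E(G)}$ for all $z\in\Omega_H^{E(H)}$. Over $\Z_2$, this always holds.

\begin{lemma}\label{lem:transfer}
Let the embedding be in range and let $Y\subseteq V(G)$. Let $\tau$ be a consistent assignment on $H$ that is defined on every $h$ whose path meets $Y$. Then $\tau$ determines $x$ on $E(Y)$, and the resulting assignment is valid on $Y$.
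\end{lemma}
\begin{proof}
The first assertion is clear. If $\beta(u)\in Y$, then the paths of all edges at $u$ meet $Y$. So $\tau$ satisfies $\chi_u$ by Lemma~\ref{lem:consistent}(a). Now apply~\eqref{eq:subst}.\qed
\end{proof}

\begin{lemma}\label{lem:few}
Let $Y\subseteq V(G)$ and $\delta:=|Y|\,p\,|E(H)|\le1$. The probability that at least $u$ of the paths $P_h$ meet $Y$ is at most $\delta^{u/(4D^3)}$.
\end{lemma}
\begin{proof}
Among these paths, $\lceil u/(4D^3)\rceil$ belong to pairwise distant edges. The paths of pairwise distant edges are independent copies of the random path. Take a union bound over the choices of the edges.\qed
\end{proof}

Let $q\ge|\Omega_G|,|\Omega_H|$ and $C_0:=256D^4(D+1)$. We call the random embedding \emph{$t$-sparse} if
\[
8t\,p\,|E(H)|\le q^{-C_0}.
\]
The constant is chosen so that $(q^{-C_0})^{m/(4D^3)}=q^{-8s}$. By Lemma~\ref{lem:few}, a $t$-sparse embedding therefore satisfies
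\begin{equation}\label{eq:few}
\Pr[\text{at least $m$ paths meet }Y]\le q^{-8s}\qquad\text{whenever }|Y|\le8t.
\end{equation}

\section{Switching Along an Embedding}

A \emph{term} is an assignment $\theta$ to at most $t$ edges of $G$. An edge $h$ of $H$ \emph{touches} $\theta$ if $P_h$ uses one of these edges. We write $I(\theta)$ for the set of edges that touch $\theta$. An assignment on $H$ \emph{satisfies} $\theta$ if it is defined on $I(\theta)$ and the values given by~\eqref{eq:subst} agree with $\theta$.

A decision tree over $H$ \emph{represents} a list $\Theta$ of terms if every consistent $1$-branch satisfies some term of $\Theta$, and no consistent extension of a $0$-branch satisfies any term of $\Theta$.

\begin{theorem}[Switching lemma]\label{thm:switch}
Let $\Theta$ be a list of at most $q^{2s}$ terms. For a $t$-sparse random embedding, with probability at least $1-q^{-5s}$, some decision tree of height at most $s$ represents $\Theta$.
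\end{theorem}

We define a canonical tree, show that a long branch lets a searcher guess many edges that touch terms, and then bound the probability of such guesses.

\subsection{The Canonical Tree}

The tree proceeds in stages. At the start of stage $i$, it has queried $E(W_{i-1})$ for a closed set $W_{i-1}$ and received the answers $\pi_{i-1}$. Initially $W_0=\emptyset$.

If $\pi_{i-1}$ is inconsistent, or if no consistent extension of it satisfies a term of $\Theta$, the tree outputs $0$. Otherwise, let $\theta_i$ be the first term satisfied by a consistent extension of $\pi_{i-1}$, and let
\[
J_i:=I(\theta_i)\setminus E(W_{i-1}).
\]
If $J_i=\emptyset$, the tree outputs $1$. Otherwise it sets
\begin{equation}\label{eq:stage}
K_i:=\cl(V(J_i)),\qquad W_i:=\cl(W_{i-1}\cup K_i^+),
\end{equation}
where $K_i^+$ consists of $K_i$ and all its neighbors. It then queries the new edges of $E(W_i)$. The neighbors of $K_i$ are the buffer mentioned in the introduction.

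By construction, this tree represents $\Theta$. We have $W_i=\cl(K_1^+\cup\dots\cup K_i^+)$. Two applications of Lemma~\ref{lem:closure} show that, as long as $\sum_{j\le i}|J_j|\le2m$,
\begin{equation}\label{eq:size}
|E(W_i)|\le D|W_i|\le8D(D+1)\sum_{j\le i}|J_j|.
\end{equation}

Call the embedding \emph{bad} if $|I(\theta)|<m$ for all $\theta\in\Theta$ and, along some branch, the tree reaches a stage $r$ with $\sum_{j\le r}|J_j|\ge m$. If all $|I(\theta)|<m$ and the embedding is not bad, then the height is at most $s$ by~\eqref{eq:size}. By~\eqref{eq:few}, some term has $|I(\theta)|\ge m$ with probability at most $q^{-6s}$. So it suffices to prove
\begin{equation}\label{eq:goal}
\Pr[\text{the embedding is bad}]\le q^{-6s}.
\end{equation}

\subsection{Witnesses and the Searcher}

Let $\ell:=\lceil m/(4D^3)\rceil$. A \emph{witness} consists of the following data.
\begin{itemize}
\item A sequence of $\ell$ pairwise distant edges of $H$, with stage numbers $1\le i_1\le\dots\le i_\ell\le m$. Let $X_i$ be the set of these edges with stage number $i$. Put $U_i:=V(X_i)$, $U_{\ge i}:=\bigcup_{j\ge i}U_j$ and $U:=U_{\ge1}$.
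\item An assignment $\zeta$ that is valid on $U$.
\item A string of $s$ values from $\Omega_H$.
\end{itemize}
Because the edges are distant, the sets $E(U_i)$ are pairwise disjoint. For the same reason, a vertex outside $U_{\ge i}$ has at most two neighbors in it, so $U_{\ge i}$ is closed.

The \emph{searcher} for a witness receives
\[
y:=a+\sum_{h\in E(U)}\zeta(h)P_h
\]
and tries to replay the canonical tree. It starts with $W_0'=\emptyset$ and the empty assignment $\pi'_0$, and runs in rounds $i=1,\dots,i_\ell$. At the start of round $i$, its \emph{view} consists of $y$, the labels of the vertices outside $U_{\ge i}$, and the paths of the edges outside $E(U_{\ge i})$. The round has three steps.
\begin{enumerate}
\item Call a term \emph{acceptable} if it is satisfied by a common consistent extension of $\pi'_{i-1}$ and the restriction of $\zeta$ to $E(U_{\ge i})$. The searcher takes the first acceptable term $\theta'_i$.
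\item It is shown the labels on $U_i$ and the paths on $E(U_i)$. It fails unless every edge of $X_i$ touches $\theta'_i$.
\item If $i<i_\ell$, it sets $J_i':=I(\theta_i')\setminus(E(W'_{i-1})\cup E(U_{\ge i+1}))$ and computes $W_i'$ as in~\eqref{eq:stage}. It extends $\pi'_{i-1}$ to an assignment $\pi_i'$ on $E(W'_i)$ with the next values of the string.
\end{enumerate}
It also fails if no term is acceptable or the string runs out. Otherwise it \emph{succeeds}.

Step~1 depends only on the view. Indeed, to test a term $\theta$, it suffices to consider extensions $\tau$ with domain $E(W'_{i-1})\cup E(U_{\ge i})\cup I(\theta)$, and the view determines this set. Under such a $\tau$, an edge $e$ of $\theta$ has the value
\[
y(e)-\sum_{h\in E(U)\setminus E(U_{\ge i})}\zeta(h)P_h(e)+\sum_{h\in I(\theta)\setminus E(U_{\ge i})}\tau(h)P_h(e),
\]
in which all paths are visible. Likewise, Step~3 depends only on the next view.

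\begin{lemma}\label{lem:complete}
If the embedding is bad, then the searcher succeeds for some witness.
\end{lemma}
\begin{proof}
Fix a branch as in the definition of badness, with $r$ minimal. Then $r\le m$ and $\sum_{j\le r}|J_j|\le2m$, so $|E(W_r)|\le2s$. Hence Lemma~\ref{lem:consistent} applies to all sets used below.

The sets $J_1,\dots,J_r$ are disjoint and have at least $m$ edges in total. Choose $\ell$ pairwise distant edges among them, and give stage number $i$ to those in $J_i$. Then $U_i\subseteq K_i$. For the string, take the answers of stages $1,\dots,r-1$, of which there are at most $s$, and pad it arbitrarily.

For $i\le r$, some consistent extension of $\pi_{i-1}$ to $E(W_{i-1})\cup J_i$ satisfies $\theta_i$. By Lemma~\ref{lem:consistent}(a) and (b), it extends to an assignment $\sigma_i$ that is valid on $W_{i-1}\cup K_i$. Let $\zeta$ agree with $\sigma_i$ on $E(U_i)$, for each $i$. Then $\zeta$ is valid on $U$, and the witness is complete.

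For $j>i$, the edges of $J_j$ have no endpoint in $W_{j-1}$, and $W_{j-1}$ contains $K_i^+$. Therefore
\begin{equation}\label{eq:buffer}
E(U_j)\cap E(K_i)=\emptyset\qquad\text{for }j>i.
\end{equation}
We claim that $\sigma_i$ and $\zeta$ agree wherever both are defined on $E(U_{\ge i})$. On $E(U_i)$, this holds by definition. If $h\in E(U_j)$ with $j>i$ is in the domain of $\sigma_i$, then $h\in E(W_{i-1})$ by~\eqref{eq:buffer}. Both $\sigma_i$ and $\sigma_j$ extend $\pi_{i-1}$, so $\zeta(h)=\sigma_j(h)=\sigma_i(h)$. This proves the claim.

Thus $\sigma_i$ and the restriction of $\zeta$ to $E(U_{\ge i})$ combine to an assignment that is valid on $W_{i-1}\cup K_i\cup U_{\ge i}$. This is a union of three closed sets, so the assignment is consistent by Lemma~\ref{lem:consistent}(c). It extends $\pi_{i-1}$ and satisfies $\theta_i$.

Now assume inductively that $W'_{i-1}=W_{i-1}$ and $\pi'_{i-1}=\pi_{i-1}$. We have just shown that $\theta_i$ is acceptable. No earlier term is acceptable, because no consistent extension of $\pi_{i-1}$ satisfies one. Hence $\theta'_i=\theta_i$. Step~2 is passed because $X_i\subseteq J_i$. Finally, $J_i\subseteq E(K_i)$ and~\eqref{eq:buffer} give $J_i'=J_i$. So $W_i'=W_i$ and $\pi'_i=\pi_i$ whenever Step~3 is executed.\qed
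\end{proof}

\subsection{The Probability of Success}

\begin{lemma}\label{lem:sound}
For every fixed witness, the searcher succeeds with probability at most $2^{2Dm}(tp)^\ell$.
\end{lemma}
\begin{proof}
Extend $\zeta$ by zeros to all edges of $H$. Then
\[
\partial y=b':=c-\beta_*(c_H-\partial\zeta).
\]
Since $\zeta$ is valid on $U$, the function $c_H-\partial\zeta$ vanishes on $U$. So $b'$ depends only on the labels outside $U$.

Consider the \emph{ideal} experiment in which labels and paths are drawn as before, but $y$ is drawn from $\gamma_{b'}$. Apply stability once for each of the at most $2Dm$ edges of $E(U)$. This shows that every outcome of labels, paths and $y$ is at most $2^{2Dm}$ times as likely in the real experiment as in the ideal one. Success depends only on this outcome, so it remains to bound its ideal probability by $(tp)^\ell$.

The ideal probability of an outcome is a product with one factor for each label, one for each path given its endpoints, and the factor $\gamma_{b'}(y)$. The labels and paths hidden at the start of round $i$ occur only in the factors of the vertices in $U_{\ge i}$ and of the edges in $E(U_{\ge i})$. Conditioned on the view, these labels are therefore still independent with distribution $\nu$, and these paths are still drawn from the routing.

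The edges of $X_i$ are disjoint and have both endpoints in $U_{\ge i}$. So, conditioned on the view, their paths are independent copies of the random path. The view determines $\theta_i'$ and the results of all earlier rounds. The random path uses one of the at most $t$ edges of $\theta_i'$ with probability at most $tp$. Hence Step~2 of round $i$ is passed with conditional probability at most $(tp)^{|X_i|}$. Multiplying over the rounds gives $(tp)^\ell$.\qed
\end{proof}

There are at most $|E(H)|^\ell\,2^{2m}\,q^{2Dm}\,q^s$ witnesses, and $2m+4Dm\le s$. Lemmas~\ref{lem:complete} and~\ref{lem:sound} show that the embedding is bad with probability at most
\[
q^{2s}\,\bigl(tp|E(H)|\bigr)^\ell\le q^{2s}q^{-8s}.
\]
This proves~\eqref{eq:goal} and Theorem~\ref{thm:switch}.

\section{Frege Bounds for Tseitin-Formulas}

We now apply the switching lemma once for each level of an evaluation.

\subsection{Raising the Level of an Evaluation}

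\begin{definition}
An \emph{interpretation of height $t$} of a CNF-formula $F$ in a flow system on $G$ assigns to each variable a decision tree of height at most $t$, and to its negation the same tree with flipped labels. For each clause $C$ of $F$, there must be a set $Y_C$ of at most two vertices such that every assignment valid on $Y_C$ contains a $1$-branch of the tree of some literal of $C$.
\end{definition}

\begin{lemma}\label{lem:raise}
Let $\Pi$ be a refutation of $F$ of size at most $2^{s-2}$. Suppose that
\begin{itemize}
\item $i=1$ and $F$ has an interpretation of height $t\le s$ on $G$, or
\item $i\ge2$, $t=s$, and $G$ is an expander with an evaluation of level $i-1$.
\end{itemize}
If a $t$-sparse random embedding of $H$ into $G$ is in range with probability at least $1/2$, then there is an evaluation of level $i$ on $H$.
\end{lemma}
\begin{proof}
The trees given on $G$ have at most $2^sq^t\le q^{2s}$ branches in total. For each disjunction $A=\bigvee_jA_j\in\mathcal A$ of depth $i$, let $\Theta_A$ list the $1$-branches of the trees $\T_{A_j}$.

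We also define a family $\mathcal Y$ of vertex sets. If $i=1$, it contains $V(\pi)$ for every branch $\pi$, and $Y_C$ for every clause $C$ of $F$ that is a line of $\Pi$. If $i\ge2$, it contains $\cl(V(\pi_1)\cup V(\pi_2))$ for all branches $\pi_1,\pi_2$. In both cases, $\mathcal Y$ has at most $q^{4s}$ members, each with at most $8t$ vertices.

By~\eqref{eq:few} and Theorem~\ref{thm:switch}, the following hold together with probability at least $1/2-2q^{-4s}>0$: the embedding is in range, fewer than $m$ paths meet each member of $\mathcal Y$, and every $\Theta_A$ is represented by a tree of height at most $s$. Fix such an embedding.

For a formula of depth less than $i$, we simulate its old tree. A query to $e$ is answered by querying all $h$ with $e\in P_h$ that were not queried before. Each new branch comes from an old branch $\pi$ with the same label, has domain $I(\pi)$, and satisfies $\pi$. So the new height is less than $m$. For a disjunction $A$ of depth $i$, we take the tree representing $\Theta_A$. Conjunctions of depth $i$ are handled by (E1).

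An assignment satisfies an old branch exactly if it contains a new branch that comes from it. This gives (E2) at depth $i$.

Let $i=1$, and suppose that $\T_{\bigvee C}$ has a consistent $0$-branch for a clause $C$ of $F$. Extend it consistently to the edges whose paths meet $Y_C$. By Lemma~\ref{lem:transfer}, the extension induces an assignment valid on $Y_C$, so it satisfies a term of $\Theta_{\bigvee C}$. This is a contradiction, and (E3) holds.

Let $i\ge2$. Suppose that a consistent assignment on $H$ contains two new branches, possibly equal, that come from $\pi_1$ and $\pi_2$. Put $Y=\cl(V(\pi_1)\cup V(\pi_2))$. Extend the union of the two new branches consistently to the edges whose paths meet $Y$. By Lemma~\ref{lem:transfer}, the extension induces an assignment that is valid on the closed set $Y$ and contains $\pi_1$ and $\pi_2$. So $\pi_1\cup\pi_2$ is consistent on $G$. It follows that (E3), and (E2) for depths less than $i$, are inherited from the old evaluation.\qed
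\end{proof}

\subsection{Proof of the Main Result}

\begin{proof}[of Theorem~\ref{thm:main}]
We work over $\Z_2$, with $q=2$ and uniform distributions $\gamma_b$. The formula $T(G,c)$ has an interpretation of height $1$ on $G$, in which each variable queries its own edge and $Y_C=\{v\}$ for the clauses of $\chi_v$.

Let $\Lambda=\lceil C\log k\rceil$ for a large absolute constant $C$. Choose $m$ maximal such that $B(\Lambda s)^d\le k$. If there is no such $m$, then $k^{1/d}/\log k=O(1)$ and there is nothing to prove. Otherwise $s=\Omega(k^{1/d}/\log k)$.

Let $H_0=G$. For $1\le i\le d$, let $H_i$ be an expander on $n_i:=Bs(\Lambda s)^{d-i}$ vertices. Then $n_1\le k/\Lambda$, and $n_i=n_{i-1}/(\Lambda s)$ for $i\ge2$. With the routings of Lemma~\ref{lem:routing} and $C$ large enough, the random embedding of $H_1$ into $G$ is $1$-sparse, and that of $H_i$ into $H_{i-1}$ is $s$-sparse for $i\ge2$.

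If there were a depth-$d$ refutation of size at most $2^{s-2}$, then $d$ applications of Lemma~\ref{lem:raise} would give an evaluation of level $d$ on $H_d$. This contradicts Lemma~\ref{lem:noeval}.\qed
\end{proof}

\subsection{The Upper Bound}

As in~\cite{GIRS}, we add up parity constraints along a tree decomposition. To get the exact depth, we first simulate resolution with auxiliary variables. The variables of $F$ have \emph{rank} $0$. A variable of rank $j\ge1$ is defined as the sum modulo~$2$ of at most $r$ variables of rank $j-1$, and its definition is encoded in CNF.

\begin{lemma}\label{lem:ext}
If $F$ and definitions of rank at most $d-1$ have a resolution refutation of length $L$ and width $w$, then $F$ has a depth-$d$ refutation of size $Lw\,2^{O(dr)}$.
\end{lemma}
\begin{proof}
We translate each literal $\xi=b$ into a set $[\xi=b]$ of formulas, and each clause into the union of these sets. For rank $0$, the set contains just the literal. Let $\xi=\xi_1+\dots+\xi_u$. For $\alpha\in\Z_2^u$, put
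\[
\Gamma_\alpha:=\bigcup_i[\xi_i=1+\alpha_i],\qquad A_\alpha:=\neg\bigvee\Gamma_\alpha,\qquad[\xi=b]:=\Bigl\{A_\alpha:\sum_i\alpha_i=b\Bigr\}.
\]
The formulas for rank $j$ have depth $j$ and total size $2^{O(jr)}$. The line $\Gamma_\alpha\cup\{A_\alpha\}$ follows from axioms by weakening and one $\bigwedge$-introduction. So the translated defining clauses are derivable. By induction on the rank, we obtain the following, each with $2^{O(dr)}$ lines. For rank $0$, the first two are axioms.
\begin{enumerate}
\item The line $[\xi=0]\cup[\xi=1]$. To get it, resolve the defining clauses on $\xi_1,\dots,\xi_u$, using item~3 for the lower rank.
\item The line $\{\neg A_\alpha,\neg A_{\alpha'}\}$ for all $A_\alpha\in[\xi=0]$ and $A_{\alpha'}\in[\xi=1]$. Since $\alpha_i\ne\alpha'_i$ for some $i$, the line $\Gamma_\alpha\cup\Gamma_{\alpha'}$ is a weakening of item~1 for $\xi_i$. Now introduce two disjunctions.
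\item A derivation of $\Gamma$ from $\Gamma\cup[\xi=0]$ and $\Gamma\cup[\xi=1]$. For each $A\in[\xi=0]$, cut the second premise against the lines of item~2 to get $\Gamma\cup\{\neg A\}$. Then cut these lines against the first premise.
\end{enumerate}
Item~3 simulates a resolution step.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:upper}]
Take a rooted tree decomposition of $G$ of width $k$ with at most $|V(G)|$ nodes. For a node $\tau$, let $Q_\tau$ be the set of edges incident to its bag. The nodes $\tau$ with $e\in Q_\tau$ form a subtree for each edge $e$. Put $r=\lceil(\Delta(k+1))^{1/d}\rceil$. Going down from the root, we can greedily color the edges with strings in $\{1,\dots,r\}^d$ so that the colors within each $Q_\tau$ are distinct.

For a subset $X$ of some $Q_\tau$ and a nonempty string $\omega$ of length at most $d$, let $\xi(X,\omega)$ stand for the sum of the variables of the edges in $X$ whose color starts with $\omega$. If there is no such edge, it is the constant $0$. Otherwise it is an edge variable if $|\omega|=d$, and it is defined as $\sum_i\xi(X,\omega i)$ if $|\omega|<d$. All ranks are at most $d-1$. Let $\mathrm{Eq}(X,b)$ be the equation $\sum_{i=1}^r\xi(X,i)=b$.

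Resolution derives the CNF of a consequence of equations in $u$ variables in length $2^{O(u)}$. In particular, it derives $\mathrm{Eq}(E(\{v\}),c(v))$ from $\chi_v$ and the definitions, which involve at most $\Delta d$ variables. For $X,X'\subseteq Q_\tau$, it derives
\[
\xi(X,\omega)+\xi(X',\omega)+\xi(X\triangle X',\omega)=0
\]
for all $\omega$, in order of decreasing length. For $|\omega|=d$ this is an identity, and every later step involves $O(r)$ variables. So we can add $\mathrm{Eq}(X,b)$ and $\mathrm{Eq}(X',b')$ to obtain $\mathrm{Eq}(X\triangle X',b+b')$ in length $2^{O(dr)}$.

Assign each vertex to a node whose bag contains it. For each node $\tau$, from the leaves up, derive the sum of the constraints of the vertices assigned in its subtree. The edges in this sum lie in $Q_\tau$ and in the set of the parent of $\tau$, so every addition takes place within one set $Q_\tau$. After $O(|V(G)|)$ additions we reach $0=1$ at the root. Lemma~\ref{lem:ext} completes the proof.\qed
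\end{proof}

\section{The Pigeonhole Principle}

The formula $\PHP_N$ has variables $y_{ij}$ for $N+1$ pigeons $i$ and $N$ holes $j$. Its clauses say that each pigeon sits in exactly one hole and each hole holds exactly one pigeon. We now use flow systems over $\Z$.

\begin{lemma}\label{lem:php}
Let $G$ be an expander on $n$ vertices with values $\{-M,\dots,M\}$, where $DMn\le N$. Then $\PHP_N$ has an interpretation of height $D$ on $G$.
\end{lemma}
\begin{proof}
Give $2M$ pigeons to each edge and $DM-c(v)$ holes to each vertex $v$. This uses $DMn$ pigeons and $DMn-1$ holes. Match the remaining pigeons and holes in a fixed way. An edge with value $x_e$ sends its first $M-x_e$ pigeons to its tail and the others to its head. Then $v$ receives $DM-\partial x(v)$ pigeons. If $\chi_v$ holds, match them in order to the holes of $v$. Otherwise, leave these holes empty.

If $j$ is a hole of $v$ and $i$ is a pigeon of an edge at $v$, then $y_{ij}$ is determined by $E(\{v\})$. All other variables are constant. For a clause about a hole of $v$, take $Y_C=\{v\}$. For a clause about a pigeon of the edge $uv$, take $Y_C=\{u,v\}$. For the remaining clauses, take $Y_C=\emptyset$.\qed
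\end{proof}

\begin{proof}[of Theorem~\ref{thm:php}]
Let $\Lambda=\lceil C\log N\rceil$ for a large constant $C$. Put
\[
M_i=\Lambda^{2(d-i)},\qquad q=2M_0+1,\qquad R=4D\Lambda q^{C_0}.
\]
Let $n_i=Bs(Rs)^{d-i}$ for $1\le i\le d$, and $n_0=DRn_1$. Choose $m$ maximal such that $DM_0n_0\le N$. As before, we may assume that such an $m$ exists, and then $s\ge N^{1/d}/(\log N)^{O(d)}$. Let $H_i$ be an expander on $n_i$ vertices with values $\{-M_i,\dots,M_i\}$.

By Lemma~\ref{lem:routing}, $G=H_{i-1}$ has a routing of load $\Lambda/n_{i-1}$ whose paths have length at most $\Lambda$. So the embedding of $H_i$ into $G$ is $D$-sparse for $i=1$ and $s$-sparse for $i\ge2$. By Lemmas~\ref{lem:php}, \ref{lem:raise} and~\ref{lem:noeval}, it only remains to find stable distributions $\gamma_b$ for which this embedding is in range with probability at least $1/2$.

Put $\lambda=3\Lambda M_i$ and $\phi(u)=e^{-|u|/\lambda}$. For $\partial a=b$, let
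\[
\gamma_b(a)=\frac{\prod_e\phi(a_e)}{Z_G(b)},\qquad Z_G(b)=\sum_{a':\,\partial a'=b}\ \prod_e\phi(a'_e).
\]
Adding $\alpha P$, where $|\alpha|\le M_i$ and $P$ has length at most $\Lambda$, changes each weight by a factor of at most $e^{1/3}$. The same then holds for $Z_G$. Since $e^{2/3}<2$, the distributions are stable.

The Fourier series $\hat\phi(\vartheta)=\sum_u\phi(u)e^{2\pi\mathrm{i}u\vartheta}$ is a multiple of a Poisson kernel and hence positive. For every spanning subgraph $G'$ of $G$,
\[
Z_{G'}(b)=\int_{[0,1]^{V(G)}}e^{-2\pi\mathrm{i}\langle b,\vartheta\rangle}\prod_{(u,v)\in E(G')}\hat\phi(\vartheta_u-\vartheta_v)\,d\vartheta\ \le\ Z_{G'}(0)\ \le\ Z_G(0).
\]
In the embedding, $b=c-\beta_*c_H$ equals $\partial P$ for a path $P$ of length at most $\Lambda$. So $Z_G(b)\ge Z_G(0)/2$. For every edge $e$ and integer $u$, we get
\[
\Pr[a_e=u]=\phi(u)\,\frac{Z_{G-e}(b-u\,\partial1_e)}{Z_G(b)}\le2\phi(u).
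\]
Thus some edge has $|a_e|>M_{i-1}/2$ with probability at most $8\lambda|E(G)|e^{-\Lambda/6}\le8Ne^{-\Lambda/6}\le1/4$. By Lemma~\ref{lem:few}, some vertex lies on at least $\Lambda$ paths with probability at most $N2^{-\Lambda/(4D^3)}\le1/4$. If neither happens, then all values in~\eqref{eq:subst} are bounded by $M_{i-1}/2+\Lambda M_i\le M_{i-1}$.\qed
\end{proof}

\section{Conclusion}

For Tseitin-formulas of bounded degree, treewidth $k$ leads to depth-$d$ refutations of size $2^{\tilde\Theta(k^{1/d})}$, up to a factor linear in the number of vertices. The lower bound rests on a switching lemma whose only requirement on the graph is a routing of small load.

Our bounds still differ by a factor of order $\log k$ in the exponent, for each fixed $d$. This factor is the overhead of the routings, and the switching lemma itself loses only constants. Removing it would show that polynomial size in depth $d$ is equivalent to treewidth $O((\log n)^d)$. We do not know whether this holds for $d\ge2$, even on expanders.

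A second question concerns refutations whose individual lines are small. For grids, a multi-switching lemma gives stronger bounds on the number of lines in that case~\cite{HR}. A multi-switching version of Theorem~\ref{thm:switch} could lead to such trade-offs on all graphs.

\end{document}
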